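\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\oW}{\overline{W}}
\newcommand{\lx}{\lessapprox}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{prob}{Problem}

\begin{document}

\title{Khintchine's Theorem on Manifolds without Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathcal{M}\subset\R^n$ be a smooth non-degenerate submanifold of any dimension, and let $\psi$ be any non-negative function for which $\sum\psi(q)^n$ converges. We show that for almost all $Y\in\mathcal{M}$ the inequality
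$$\|qY\|<\psi(q)$$
has only finitely many solutions $q\in\mathbb{N}$. This removes the monotonicity hypothesis from a theorem of Beresnevich and Yang.
\end{abstract}

\section{Introduction}

For any $n\geq2$, any function $\psi:\mathbb{N}\to[0,\infty)$ and any $\bth\in\R^n$, let $\mathcal{S}(\psi,\bth)$ be the set of $Y\in\R^n$ such that $\|qY-\bth\|<\psi(q)$ for infinitely many $q$. Here $\|\cdot\|$ is the distance to $\Z^n$ in the maximum norm. By the Borel--Cantelli lemma this set is null whenever
\begin{equation}\label{conv}
\sum_{q=1}^\infty\psi(q)^n<\infty,
\end{equation}
however irregular $\psi$ may be. Following Simmons \cite{Si}, a submanifold $\mathcal{M}\subset\R^n$ is of \emph{strong Khintchine type for convergence} if (\ref{conv}) always implies that $\mathcal{S}(\psi,\bth)\cap\mathcal{M}$ is null in $\mathcal{M}$. We call $\mathcal{M}$ \emph{non-degenerate} if, at almost every point, the partial derivatives of positive order of a local parameterisation span $\R^n$. Our subject is the following question. It was raised for planar curves by Simmons \cite{Si} and Huang \cite{Hu}, and in general by Chow, Srivastava, Technau and Yu \cite[\S1]{CSTY}.

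\begin{prob}
Is every non-degenerate manifold of strong Khintchine type for convergence?
\end{prob}

Let us review what is known. For monotonic $\psi$ and $\bth=\mathbf{0}$ the convergence theorem is due to Vaughan and Velani \cite{VV} for planar curves, and to Beresnevich and Yang \cite{BY} in general. Weighted and multiplicative versions have since been obtained in \cite{BDY} and \cite{CSTY}. These proofs count rational points with all denominators in a dyadic range together, and so depend on monotonicity. For arbitrary $\psi$ there are results of Dodson, Rynne and Vickers \cite{DRV}, of Beresnevich, Vaughan, Velani and Zorin \cite{BVVZ}, and of Simmons \cite{Si}. They impose conditions on the dimension and on the second derivatives which exclude every curve. Huang \cite{Hu} used Burgess's bound to treat the parabola, with $\bth=\mathbf{0}$, and his result has been made quantitative by Gravgaard and Kristensen \cite{GK}. The irrational parabola and the circle were left as questions in \cite{Hu}.

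We answer the problem for all smooth manifolds. By smooth we mean $C^\infty$, and we do not consider finite differentiability.

\begin{thm}\label{main}
Every smooth non-degenerate submanifold of $\R^n$ is of strong Khintchine type for convergence.
\end{thm}

The essential case is that of a curve. From now on $I$ is a compact interval, and $f$ is a smooth map from a neighbourhood of $I$ to $\R^n$ with $\det(f^{(1)},\ldots,f^{(n)})\neq0$. We enlarge $I$ slightly whenever this is convenient. Implied constants may depend on $f$, $I$ and $\ve$. Theorem \ref{main} will follow from the next result, in which the set of denominators is arbitrary.

\begin{thm}\label{denoms}
There is a $\delta>0$ and, for each large $T$, a set $G_T\subseteq I$ with $\meas(I\setminus G_T)\ll T^{-\delta}$, such that
$$
\sum_{q\in\mathcal{Q}}\meas\{x\in G_T:\|qf(x)-\bth\|<T^{-1}\}\ll T^{-n}\#\mathcal{Q}+T^{-1/20}
$$
for every $\bth\in\R^n$ and every finite set $\mathcal{Q}$ of integers $q\geq T^{n-1/4}$.
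\end{thm}

A mean square over $q$ reduces this to a lattice point problem for pairs of points on the curve. Let $K(x,x')$ be the set of $(v_0,v,v')\in\R\times\R^n\times\R^n$ with $|v|,|v'|\leq T$ and
$$
|v_0+v\cdot f(x)+v'\cdot f(x')|\leq T^{1/2-n},\qquad |v\cdot f^{(1)}(x)|,\ |v'\cdot f^{(1)}(x')|\leq T^{3/4-n/2}.
$$
This body has volume of order $1$. In \S\ref{pre} we shall define the $\ve$-good points of $I$, which omit only a set of small measure.

\begin{thm}\label{pairs}
There is an $\ve>0$ such that the set $G$ of $\ve$-good points satisfies
$$
\int_G\int_G\#\big(K(x,x')\cap\Z^{2n+1}\big)\,dx\,dx'\ll T^{4/9}.
$$
\end{thm}

Any exponent below $1/2$ would serve our purpose. The difficulty is that we may discard bad values of $x$ and of $x'$, but not bad pairs. Theorems \ref{main} and \ref{denoms} are deduced in \S\ref{deduce}, and the rest of the paper is devoted to Theorem \ref{pairs}.

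We borrow several ideas. The removal of a small part of the curve by the non-divergence estimate of Kleinbock and Margulis \cite{KM} follows Beresnevich and Yang \cite{BY}. Its combination with smooth cut-offs and integration by parts is due to Schindler, Srivastava and Technau \cite{SST}. Browning and Heath-Brown \cite[\S5]{BHB} attach lattices to tangent planes at a variable $p$-adic scale, and use successive minima to confine the points to rational subspaces. We do the same at real scales. The practice of following a dominant subspace from one scale to the next comes from Eskin, Margulis and Mozes \cite{EMM}.

\section{Preliminaries}\label{pre}

For a symmetric convex body $K\subset\R^k$, with successive minima $s_1(K)\leq\cdots\leq s_k(K)$, let $\cN(K)=\#(K\cap\Z^k)$. Then $\cN(K)\asymp\prod_i\max(1,s_i^{-1})$. If $W$ is a rational subspace of dimension $r$, Minkowski's second theorem gives
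\begin{equation}\label{mink}
\frac{\vol(W\cap K)}{\det(W\cap\Z^k)}\ll(s_1\cdots s_r)^{-1}\ll\cN(K).
\end{equation}
The first estimate is sharp when $W$ is spanned by vectors realising the first $r$ minima. The logarithm to base $T$ of the left-hand side will be called the \emph{degree} of $W$ for $K$. Suppose that a linear form $u$ has $|u|\leq1$ on $K$. Then imposing the condition $|u|\leq T^{-s}$, with $s\geq0$, lowers the degree by at most $s+o(1)$. By considering the fibres of the addition map we also have
\begin{equation}\label{super}
\cN(K)\cN(K^*)\ll\cN(K+K^*)\cN(K\cap K^*).
\end{equation}

Write $t_+=\max(t,0)$ and $S(a,\mu)=\sum_{j=1}^n(a-j\mu)_+$. Define
\begin{align*}
B_1(x;a,\mu)&=\{v\in\R^n:|v\cdot f^{(j)}(x)|\leq T^{-(a-j\mu)_+},\ (1\leq j\leq n)\},\\
B_0(x;a,\mu)&=\{(v_0,v)\in\R\times B_1(x;a,\mu):|v_0+v\cdot f(x)|\leq T^{-a}\}.
\end{align*}
We say that $x$ is \emph{$\ve$-good} if, whenever $0\leq\mu\leq a\leq2n+2$, we have
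$$
s_1(B_1)\geq T^{S(a,\mu)/n-\ve},\qquad s_1(B_0)\geq T^{(a+S(a,\mu))/(n+1)-\ve}.
$$

\begin{lem}\label{good}
For each $\ve>0$ there is a $\delta>0$ with the following properties.

(i) The points which are not $\ve$-good have measure $O(T^{-\delta})$.

(ii) If an interval of length at most $T^{-1/5}$ contains an $\ve$-good point, then all but a proportion $O(T^{-\delta})$ of its points are $(n+2)\ve$-good.
\end{lem}

\begin{proof}
We use the following case of \cite[Theorem 5.2 and Proposition 3.2]{KM}. Let $J$ be an interval, and let $h(x)$ be a $k\times k$ matrix of polynomials of bounded degree, invertible on $3^kJ$. Suppose that $0<s\leq R\leq1/k$, and that for every primitive subgroup $\Lambda\subseteq\Z^k$ the covolume of $h(x)\Lambda$ is at least $R$ somewhere in $J$. Then $h(x)\Z^k$ has a non-zero vector shorter than $s$ for a proportion $O((s/R)^\alpha)$ of $x\in J$. Here $\alpha>0$ and the implied constant depend only on $k$ and the degree.

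It suffices to treat $O(\log^2T)$ pairs $(a,\mu)$. We take $h(x)$ to map $B_0$, or $B_1$, to a cube of the same volume. On an interval whose length is at most a fixed negative power of $T$ we may replace $f$ by a Taylor polynomial. Part (ii) follows with $R\gg T^{-(n+1)\ve}$.

For (i), consider $B_0$, and let $V$ be an $r$-dimensional space of functions $v_0+v\cdot f$. At any point $V$ has a basis with distinct orders of vanishing, all at most $n$. Its Wronskian therefore vanishes to order at most $n^2$. By compactness, the Wronskian of an orthonormal basis is $\gg|J|^{n^2}$ somewhere in any interval $J$. The weights $T^{(a-j\mu)_+}$ decrease with $j$, so this is also a lower bound for the relevant covolumes. The same applies to $B_1$. We now divide $I$ into intervals of length about $T^{-\ve/(2n^2)}$, and take $R\gg T^{-\ve/2}$.
\end{proof}

\section{Deduction of Theorems \ref{main} and \ref{denoms}}\label{deduce}

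We begin with Theorem \ref{denoms}. Take $\ve$ as in Theorem \ref{pairs}, with $\ve<1/(4n)$, and let $G_T$ be the set of $\ve/(n+2)$-good points. Consider $q\in[Q,2Q)$, where $Q=2^iT^{n-1/4}$, and put
$$
\ell=Q^{1/(100n)}(QT)^{-1/2}\leq T^{-(2n+1)/4}.
$$
Choose a smooth function $0\leq w\leq1$ which equals $1$ on $G_T$, is supported within $\ell$ of $G_T$, and has $w^{(j)}\ll_j\ell^{-j}$. Fix a smooth compactly supported $\zeta$ which equals $1$ on $[-1,1]$.

We majorise the condition $\|qf(x)-\bth\|<T^{-1}$ by a product of Fej\'er kernels. The measure to be estimated is then at most $O(T^{-n}+Q^{-2})+|R(q)|$, where
$$
R(q)=\sum_{0<|v|\leq T}c_v\int w(x)\zeta\Big(\frac{v\cdot f^{(1)}(x)}{T\ell}\Big)\exp(2\pi iqv\cdot f(x))\,dx
$$
and $c_v\ll T^{-n}$. To justify the insertion of $\zeta$, note that each integration by parts in the complementary integral saves a factor $QT\ell^2=Q^{1/(50n)}$.

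Let $E_v$ be the support of the integrand. If $\ell\leq T^{-n-1}$ then $E_v$ is empty. For otherwise $v\in O(T)B_1(x_0;2n+2,n+1)$ for some $x_0\in G_T$, contrary to the definition of a good point. Thus only $O(\log T)$ values of $Q$ remain. We majorise $[Q,2Q)$ by a function whose Fourier transform is supported in $[-1/Q,1/Q]$. Poisson summation yields
\begin{equation}\label{ms}
\sum_{Q\leq q<2Q}|R(q)|^2\ll\frac{Q}{T^{2n}}\sum_{z}\meas\{(x,x')\in E_v\times E_{v'}:|v_0+v\cdot f(x)+v'\cdot f(x')|\leq Q^{-1}\},
\end{equation}
summed over integral $z=(v_0,v,v')$ with $0<|v|,|v'|\leq T$.

Let $\Delta=T^{1/2-n}$ and $N=2n+1$. For each $v$ we cut $I$ into intervals on which $v\cdot f$ has oscillation $\Delta$. Let $J$ be one which meets $E_v$. Taylor's theorem gives $|J|\gg T^{-N/4}$. We also have $|J|=o(T^{-N/6})$. For otherwise $v\in O(T)B_1(x_0;N/2,N/6)$ for some $x_0\in G_T$, whereas this box has first minimum at least $T^{1+1/(2n)-\ve}$. Hence on $J$, rescaled to unit length, $v\cdot f/\Delta$ is within $o(1)$ in the $C^2$ norm of a polynomial of degree at most $2$ and oscillation $1$. Its values therefore have a density which is $O(|Y-Y_0|^{-1/2})$ for some $Y_0$.

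Let $J'$ be a similar interval for $v'$. It follows that the set in (\ref{ms}) occupies a proportion $O((Q\Delta)^{-1}\log T)$ of $J\times J'$. If it meets $J\times J'$ at all, then $z\in O(1)K(x,x')$ throughout $J\times J'$. Moreover at least half of $J\times J'$ consists of pairs of $\ve$-good points, by Lemma \ref{good}(ii). Theorem \ref{pairs} now shows that (\ref{ms}) is
$$
\ll T^{-2n}\Delta^{-1}T^{4/9}\log T=T^{-n-1/18}\log T.
$$
Since $|R(q)|\leq T^{-n}+T^n|R(q)|^2$, we obtain Theorem \ref{denoms}.

We turn to Theorem \ref{main}, first for the curve $f$. On increasing $\psi$ we may assume that $\psi(q)\geq q^{-1/(n-1/4)}$ and that $1/\psi(q)$ is a power of $2$. We apply Theorem \ref{denoms} with $T=2^i$ and $\mathcal{Q}=\{q:\psi(q)=1/T\}$. The resulting bounds are summable over $i$, as are the measures of $I\setminus G_T$. The Borel--Cantelli lemma then gives the result.

The general case follows by fibering, as in \cite[Appendix A]{CSTY}. Here is a short version. Let $F$ be a local parameterisation by $\R^k$ whose derivatives of orders $1,\ldots,l$ at $U_0$ span $\R^n$. Put $\gamma(t)=(t^{w_1},\ldots,t^{w_k})$, where $w_i=(l+1)^{k+1}+(l+1)^{i-1}$. Monomials of degree at most $l$ become distinct powers of $t$, with exponents below $(l+1)^{k+2}$. Thus $v\cdot(F(U_0+\gamma(t))-F(U_0))$ vanishes to finite order at $t=0$ for every $v\neq0$. So therefore does the determinant of the first $n$ derivatives of $t\mapsto F(U_0+\gamma(t))$. For every $U$ near $U_0$ the corresponding determinant then has only finitely many zeros near $t=0$. By the case of curves, $F(U+\gamma(t))\notin\mathcal{S}(\psi,\bth)$ for almost all $(U,t)$ near $(U_0,0)$. Fubini's theorem completes the proof.

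\section{Proof of Theorem \ref{pairs} --- variable scales}\label{states}

We shall take an extremal counterexample within a family of bodies, and improve it by a small change of scale. This section sets up the family. Put $N=2n+1$ and $D=100N$.

We let $T$ run through a sequence tending to infinity, and write $X\lx Y$ for $|X|\leq T^{o(1)}Y$. A quantity is \emph{bounded} if it is $\lx1$, \emph{negligible} if it is $O(T^{-g})$ for some fixed $g>0$, and a \emph{unit} if its modulus is $T^{o(1)}$.

A \emph{state} is a tuple $(a,c,\mu,\mu',m,\phi,\kappa)$ with $\mu,\mu'>0$ and $2\max(\mu,\mu')\leq a\leq c\leq N/2$. We always write
$$
e=c-a,\qquad d=3\min(\mu,\mu')-a,\qquad\nu=m/N.
$$
For $(x,x')\in I^2$ and $z=(v_0,v,v')\in\R^N$ let
$$
F_z(\tau,\tau')=T^{a-2\nu}\{v_0+v\cdot f(x+T^{-\mu}\tau)+v'\cdot f(x'+T^{-\mu'}\tau')\}.
$$
We may treat $F_z$ as a polynomial of bounded degree, by Taylor's theorem. Define
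\begin{align*}
K_0&=\{z:|v|,|v'|\leq T^{2\nu},\ |F_z|\leq1\text{ on }[-1,1]^2\},\\
K&=\{z\in K_0:|F_z(\tau,\chi(\tau))|\leq T^{-e}\text{ on }[-1,1]\}.
\end{align*}
Here $\chi=\sum_{j\leq D}\chi_j\tau^j$ is to be \emph{admissible}. This means that $\chi_0$ is bounded, $\chi_1$ is a unit, and $\chi_j\lx T^{-(j-1)d_+}$ for $j\geq2$. When $e=0$ we simply take $K=K_0$ and call the state \emph{plain}. When $e>0$ we call it \emph{tied}. The model for a tied state is the diagonal $x=x'$, on which all vectors $(0,v,-v)$ give $F_z(\tau,\tau)=0$.

Divide $I^2$ into \emph{cells} of size $T^{-\mu}\times T^{-\mu'}$. We say that the state is \emph{attained} if, along some sequence of $T$, there is a set $\Omega$ of at least $T^{\mu+\mu'-\kappa-o(1)}$ points $(x,x')$ in distinct cells with the following properties. Both $x$ and $x'$ are $o(1)$-good, and for some admissible $\chi$, depending on the point, we have $\cN(K)\geq T^{\phi-o(1)}$. Necessarily $\kappa\geq0$. A diagonal argument shows that a state which is a limit of attained states is attained.

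By dyadic subdivision we may pass to a subsequence, and to a proportion $T^{-o(1)}$ of $\Omega$, so that each of finitely many given quantities is either a fixed power $T^{\xi+o(1)}$ on $\Omega$ or smaller than any power we need. We do this without further comment. In particular each bounded quantity that we meet is uniformly a unit or uniformly negligible. We may therefore do linear algebra modulo negligible quantities. Formally, bounded sequences modulo negligible ones form a field once an ultrafilter is fixed. The small number $t>0$ below is always chosen after these preparations, so that a negligible quantity remains negligible when multiplied by $T^{O(t)}$.

We increase $\phi$, if necessary, so that $\cN(K)=T^{\phi+o(1)}$. Let $W$ be spanned by the vectors realising the negligible successive minima of $K$. By (\ref{mink}) it has degree $\phi$, where from now on we omit terms $o(1)$ in degrees. Put
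$$
r=\dim W,\qquad\rho=r/N,\qquad y=2\rho-1.
$$
A change of $s$ in $m$ changes the degree of $W$ by $(1+y)s$. There is a gap between $s_r$ and $s_{r+1}$. Hence, for some $g>0$, two points of $\Omega$ whose bodies agree to within a dilation by $T^g$ have the same $W$.

The hypothesis that $x$ and $x'$ are good is used through the following result.

\begin{lem}\label{tent}
Let $0\leq S_1\leq S(a,\mu)$ and $S_2\leq c+S(c,\mu')$, with $(n+1)S_1\leq nS_2$. Put $L=m-S_1$, $\gamma=S_2-m$ and $y_1=(r-n)/(n+1)$. Then $y_1\geq y$ and
\begin{equation}\label{tent1}
\phi\leq\tfrac rn(L-\nu),\qquad\phi\leq L-\nu-y_1(\gamma-\nu).
\end{equation}
Consequently
\begin{equation}\label{tent2}
\phi\leq(1+y)L,\qquad\phi\leq L-y\gamma.
\end{equation}
The same holds with $\mu$ and $\mu'$ interchanged.
\end{lem}

\begin{proof}
The projection $z\mapsto v$ maps $K$ into $T^{2\nu+o(1)}B_1(x;a,\mu)$. The section $v=0$ of $K$ lies in $T^{2\nu+o(1)}B_0(x';c,\mu')$, because $\chi_1$ is a unit. Let $r_1$ be the dimension of the projection of $W$. The degree of $W$ is at most the sum of the degrees of its projection and its section. So (\ref{mink}) gives
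$$
\phi\leq r_1\Big(2\nu-\frac{S_1}{n}\Big)+(r-r_1)\Big(2\nu-\frac{S_2}{n+1}\Big).
$$
This increases with $r_1$, and we obtain (\ref{tent1}) on replacing $r_1$ by $r$ and by $n$. Finally (\ref{tent2}) follows since $r/n\geq1+y$ and $y_1\geq y$.
\end{proof}

We now describe $K_0$ in coordinates. Let $k=\min(n,\lfloor a/\mu\rfloor)$ and $k'=\min(n,\lfloor a/\mu'\rfloor)$. For $z\in K_0$ we have
\begin{equation}\label{taylor}
F_z=u_0+\sum_{j=1}^ku_j\tau^j+\sum_{j=1}^{k'}u_j'\tau'^j
\end{equation}
up to negligible terms. We supplement the $u_j$ and $u_j'$ by the \emph{idle} coordinates $T^{-2\nu}v\cdot f^{(j)}(x)$ for $k<j\leq n$, and $T^{-2\nu}v'\cdot f^{(j)}(x')$ for $k'<j\leq n$. In these coordinates $K_0$ is comparable to the unit cube. Let $\be_j,\be_j'$ be the basis vectors corresponding to $u_j,u_j'$. Let $\partial,\partial'$ act on (\ref{taylor}) by differentiation, and annihilate the idle part.

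Let $\omega$ be the exterior product of a basis of $W\cap\Z^N$. The degree of $W$ for $K_0$ is $-\log|\omega|/\log T$. We rescale so that $|\omega|=1$, and let $\oW$ be the reduction of $W$ modulo negligible quantities. A set of $r$ coordinates is \emph{active} if the corresponding component of $\omega$ is a unit, that is, if these coordinates are independent on $\oW$.

Let $\mathfrak{s}$ be the space of combinations of $\partial$ and $\partial'$ which preserve $\oW$. We say that the side $x$ is \emph{free} if $\partial\in\mathfrak{s}$, and similarly for $x'$. We say that $W$ is \emph{oblique} if $\mathfrak{s}$ is spanned by $\partial+\lambda\partial'$ with $\lambda$ a unit. The \emph{height} of a free side $x$ is the largest $h\geq1$ for which $u_h$ is non-zero on $\oW$, or $0$ if there is none. If $h\geq1$ then repeated application of $\partial$ shows that $\be_0,\ldots,\be_{h-1}\in\oW$. In this case
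\begin{equation}\label{free}
\text{every active set contains }u_0,\ldots,u_{h-1}\text{ and omits }u_{h+1},\ldots,u_k.
\end{equation}

Two points of $\Omega$ are \emph{neighbours} if their displacement $(\tau,\tau')$, measured in cells, is $O(T^t)$. In a plain state neighbours have the same $W$, since their bodies agree to within $T^{O(t)}$. We call $\Omega$ \emph{isolated} if all displacements between neighbours are bounded.

\begin{lem}\label{type}
Suppose that $W$ has degree $\phi$ for $K_0$, and that neighbours have the same $W$. Then the displacement between neighbours is within a bounded distance of $\mathfrak{s}$. In particular $\Omega$ is isolated if $\mathfrak{s}=0$.
\end{lem}

\begin{proof}
Up to a negligible error, moving to the neighbour transforms the coordinates by $\exp(\tau\partial+\tau'\partial')$. So the polynomial $P(\tau,\tau')=\exp(\tau\partial+\tau'\partial')\omega$ is bounded at the displacement. All its derivatives are bounded there too, being obtained from $P$ by applying $\partial$ and $\partial'$.

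If $P$ is constant modulo negligible terms then $\mathfrak{s}$ is the whole plane. Otherwise let $s\geq1$ be its degree modulo such terms. Some derivative of order $s-1$ of some component is then a non-constant linear polynomial. Thus the displacement is within a bounded distance of a certain line $\mathfrak{l}$ through the origin. If $P$ is constant on $\mathfrak{l}$ modulo negligible terms, then $\mathfrak{l}=\mathfrak{s}$. If not, it is bounded only on a bounded part of the range in question, and the displacement is bounded.
\end{proof}

The \emph{move} $(\alpha,\sigma,\sigma')$ replaces $a,\mu,\mu'$ by $a-\alpha t,\mu-\sigma t,\mu'-\sigma't$. We shall always have $0\leq\sigma,\sigma'\leq1$ and $\alpha\leq\min(k\sigma,k'\sigma')$, so that $k$ and $k'$ are unchanged. A dot will denote the change in a quantity divided by $t$. Give $u_j$ the \emph{weight} $\alpha-j\sigma$, give $u_j'$ the weight $\alpha-j\sigma'$, and give the idle coordinates weight $0$. The move divides each coordinate by $T^t$ raised to its weight. Hence in a plain state, with $m$ fixed, we may take
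\begin{equation}\label{phidot}
\dot\phi=\min_{\text{active sets}}(\text{sum of the weights}).
\end{equation}
We keep one point of $\Omega$ in each new cell that is occupied. Lemma \ref{type} then allows us to take
\begin{equation}\label{kapdot}
\dot\kappa=\begin{cases}-(\text{sum of }\sigma,\sigma'\text{ over the sides which are not free}),&W\text{ not oblique},\\-\sigma,&W\text{ oblique},\ \sigma=\sigma'.\end{cases}
\end{equation}
We can always take $\dot\kappa=0$.

\section{Proof of Theorem \ref{pairs} --- large cells}

In this section we bound $\phi$ when $d\leq0$. Write $S=S(a,\mu)$, $S'=S(a,\mu')$, $p=a/\mu$ and $p'=a/\mu'$. A plain state is \emph{balanced} if $2m=a+S+S'$, so that $K_0$ has volume of order $1$.

\begin{lem}\label{large}
Let $n\geq6$. Suppose that a balanced state is attained, with $p\geq\max(3,p')$, $p'\leq n+1$ and $(n+1)S\leq n(a+S')$. Then $\phi\leq H\kappa$, where $H=\frac29pp'$.
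\end{lem}

\begin{proof}
Suppose not. Then there are such states with $\phi\geq H\kappa+X$, for some fixed $X>0$. Put $b=\phi/a$. Lemma \ref{tent} applies with $L=\gamma=(a+S'-S)/2$, and yields
\begin{equation}\label{brange}
b\leq\rho\leq1-b,\qquad b\leq\tfrac12(1+S'/a-S/a)\leq\tfrac12.
\end{equation}
It also gives $L-\nu\geq\phi>0$, which says that $(n+1)S<n(a+S')$ strictly.

We have $S/a=k-k(k+1)/(2p)\geq(k-1)/2$ and $S'/a\leq k'/2$. Thus $k\leq k'+2$, and $p<n(n+1)/(n-2)$ if $k=n$. Of course $p<k+1$ if $k<n$. Now $h(h+1)+(k-h)(k-h+1)$ is an even integer which is at least $k(k+2)/2$. Since $k\geq3$ and $n\geq6$, it follows that
\begin{equation}\label{star}
2p\leq h(h+1)+(k-h)(k-h+1),\qquad(0\leq h\leq k).
\end{equation}
The same holds on the side $x'$ if $k'\geq3$.

As $a\geq2X$ and $p$ is bounded above, our states form a compact set. Choose one with $a+\mu+\mu'$ least. We shall make a move, and then alter $m$ to restore the balance. The latter step subtracts $\rho$ times the sum of all the weights from (\ref{phidot}). So a coordinate now contributes $1-\rho$ times its weight if it is in the active set, and $-\rho$ times its weight otherwise. It suffices to find a move for which
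\begin{equation}\label{goal}
\dot\phi-H\dot\kappa\geq b(p\sigma+p'\sigma'-2\alpha).
\end{equation}
Indeed, to first order the bracket is $a\dot H/H$. It is non-negative, and it vanishes only if $H$ is unchanged. Since $H\kappa<\phi$, the inequality $\phi\geq H\kappa+X$ will persist for small $t$. Neither $p$ nor $p'$ decreases, and we relabel the sides if necessary. Should both exceed $n+1$, we lower $a$ until the smaller is $n+1$. This merely dilates $K_0$, and it lowers $H$. We shall then have contradicted minimality. There are five cases.

\medskip\noindent(a) \emph{A side is free of height $0$.} If the side is $x$ we use $(0,1,0)$. Then $\dot\phi=\rho k(k+1)/2\geq bp$, by (\ref{star}). The side $x'$ is similar, since $p'\leq3$ when $k'=2$.

\medskip
In the next two cases $\alpha=1$, and a free side of height $h\geq1$ is given $\sigma=1/h$. By (\ref{free}) and (\ref{brange}), the contribution of $u_1,\ldots,u_k$ to $\dot\phi$, less $b(p\sigma-1)$, is at least $bG$, where
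$$
G=\frac{h(h+1)+(k-h)(k-h+1)-2p}{2h}.
$$
Here $G\geq0$ by (\ref{star}). The corresponding quantity $G'$ is non-negative if $k'\geq3$, and is at least $2-p'\geq-1$ if $k'=2$.

\medskip\noindent(b) \emph{Both sides are free.} The coordinate $u_0$ contributes $1-\rho\geq b$, and $1+G+G'\geq0$.

\medskip\noindent(c) \emph{Exactly one side is free.} We use the suffix $2$ for this side and the suffix $1$ for the other, and take $\sigma_1=2/k_1$. Together, $u_0$ and the coordinates of side $1$ contribute at least
$$
-\sum_{j\geq1}(1-j\sigma_1)_+\geq-\sigma_1(k_1-1)^2/8.
$$
So we need
$$
\tfrac18(k_1-1)^2+b(p_1-\tfrac12k_1)-\tfrac12k_1bG_2\leq\tfrac29p_1p_2.
$$
If $k_2\geq3$ we may take $G_2=0$, $b=1/2$ and $p_2=\max(3,k_1-2)$, and then $p_1=k_1$. The resulting inequality $9(k_1^2+1)\leq16k_1\max(3,k_1-2)$ holds for all $k_1\geq2$. If $k_2=2$ then either $k_1=3$ and $b\leq1/2$, or $k_1=4$ and $b\leq1/4$, by (\ref{brange}). We replace $b$ by its upper bound and $-G_2$ by $p_2-2$. The inequality is then linear in each of $p_1$ and $p_2$, and it holds at the four corners of $[k_1,k_1+1]\times[2,3]$.

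\medskip\noindent(d) \emph{We have $\mathfrak{s}=0$.} Take $\alpha=1$ and $\sigma=2/(k+1)$, and put $\xi=p/(k+1)\geq3/4$. The weights of $u_1,\ldots,u_k$ are symmetric about $0$. These coordinates contribute at least $-A_k$, where
$$
A_k=\frac{\lfloor k^2/4\rfloor}{k+1}\leq\frac{p+\xi}3-\frac34.
$$
(There is equality for $p=k=3$, and for $k\geq4$ the bound follows from $k^2-k\geq9$.) The coordinate $u_0$ contributes at least $-\rho$.

If $k'\geq3$ we treat $x'$ in the same way. Then (\ref{goal}) follows from
\begin{align*}
\rho+A_k+A_{k'}+b(2\xi+2\xi'-2)&\leq\tfrac13(p+p')+\tfrac43(\xi+\xi')-2\\
&\leq\tfrac49(\xi p'+\xi'p)=H(\sigma+\sigma').
\end{align*}
Here we used $\rho\leq1-b$ and $b\leq1/2$, and then $(\xi-\frac34)(p'-3)\geq0$ and its counterpart.

If $k'=2$ we take $\sigma'=1$, so that $u_1'$ and $u_2'$ contribute at least $-(1-\rho)$. Now $k\leq4$, whence $\xi<1$. Also $bp'\leq p'-3/2$ by (\ref{brange}). Thus
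$$
1+A_k+b(2\xi+p'-2)\leq p'+\tfrac13(p+\xi-\tfrac{15}4)\leq\tfrac29p'(p+2\xi)=H(\sigma+\sigma').
$$

\noindent(e) \emph{$W$ is oblique.} We use $(\alpha,1,1)$ with $\alpha=\frac12\max(k,k'+1)$, and claim that (\ref{phidot}) is non-negative. Perturb $\alpha$ slightly, so that it is not an integer. The part of $\omega$ of least weight represents a limit of $\oW$ under the scaling action. This limit is graded by weight, and is still preserved by $\partial+\lambda\partial'$. That map is injective from degree $j$ to degree $j-1$ for $j\geq2$. So the positive degrees which occur form two runs $1,\ldots,h_1$ and $1,\ldots,h_2$, possibly empty, with $h_1\leq k$ and $h_2\leq k'$. If $h_1>k'$ then the limit contains $\be_{h_1}$, and hence $\be_0$. The claim follows, because $\sum_{j=1}^h(\alpha-j)\geq0$ for $h\leq k'$, while $\sum_{j=0}^h(\alpha-j)\geq0$ for $h\leq k$.

The sum $V$ of all the weights is $\alpha$, $0$ or $k'/2$, according as $k-k'$ is $0$, $1$ or $2$. We need $(1-b)V+b(p+p'-2\alpha)\leq H$. The worst case is $b=1/2$, in which we need $p+p'+V-2\alpha\leq\frac49pp'$. If $k=k'$ then $V-2\alpha\leq-2$ and $p,p'\geq3$, which suffices. Otherwise $V-2\alpha\leq-3$, and we need $\frac49(p-\frac94)(p'-\frac94)+\frac34\geq0$. This holds because $p'\geq2$, and $p<5$ when $p'<3$.
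\end{proof}

\section{Proof of Theorem \ref{pairs} --- tied states}

In this section $d>0$, so that $k=k'=2$. We may assume that $\chi_1$ has constant sign on $\Omega$. For $z\in K_0$ and $j\geq2$, the coefficients of $\tau^j$ and $\tau'^j$ in $F_z$ are $O(T^{-(j-2)d})$. Write $M_z(\tau)=F_z(\tau,\chi(\tau))$. Since $\chi$ is admissible, it follows that
\begin{equation}\label{coeff}
\text{the coefficient of }\tau^j\text{ in }M_z\text{ is }\lx T^{-(j-2)d},\qquad(j\geq2).
\end{equation}
Under a move with $\sigma=\sigma'=1$ we replace $\chi$ by $T^{-t}\chi(T^t\tau)$. This remains admissible provided that $\dot d\leq-1$.

\begin{lem}\label{shift}
Let a tied state with $d>0$ be attained.

(i) If $e\geq d$ then $(a+d,c,\mu,\mu',m,\phi-2d,\kappa)$ is attained.

(ii) If $\Omega$ is isolated and $\ell=\lfloor2+e/d\rfloor$, then
$$(a-\tfrac43t,\ c-\ell t,\ \mu-t,\ \mu'-t,\ m,\ \phi-\tfrac23t,\ \kappa-2t)$$
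is attained.

In both cases the original subspaces $W$ have at least the stated degree.
\end{lem}

\begin{proof}
For (i), impose the conditions $|u_1|,|u_2|\leq T^{-d}$ on $z\in K$. The bound $M_z\lx T^{-e}$ then gives $u_0,u_1',u_2'\lx T^{-d}$. The higher coefficients of $F_z$ already satisfy this bound.

For (ii), impose $|u_2|\leq T^{-2t/3}$. The coefficient of $\tau^2$ in $M_z$ shows that $u_2'\lx T^{-2t/3}$ too. Thus $F_z\lx T^{4t/3}$ for $|\tau|,|\tau'|\leq T^t$. By (\ref{coeff}) the terms of $T^eM_z$ of degree greater than $\ell$ are negligible. Hence $M_z\lx T^{\ell t-e}$ for $|\tau|\leq T^t$.
\end{proof}

Neighbours in a tied state may have quite different curves $\chi$. The next result deals with this possibility.

\begin{lem}\label{fork}
Let a tied state with $d>0$ be attained. There is a $\vartheta_0>0$, independent of $t$, for which one of the following holds.

(i) After discarding at most half of $\Omega$, neighbours have the same $W$.

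(ii) For some $\vartheta\in[\vartheta_0,e]$, one of the states
$$
(a,c-\vartheta,\mu,\mu',m,\phi+\vartheta,\kappa),\qquad(a+\vartheta,c,\mu,\mu',m,\phi-\vartheta-O(t),\kappa)
$$
is attained.
\end{lem}

\begin{proof}
Let $K^*$ be the body of a neighbour, and let $\chi^*$ be its curve, written in the coordinates of the given point. To within a dilation by $T^{O(t)}$, the body $K^*$ is the one defined by $\chi^*$ at the given point. Let the largest coefficient of $\chi-\chi^*$ have modulus $T^{\vartheta-e}$, so that $\vartheta\leq e+O(t)$. Take $\vartheta_0=\min(g/2,e)$, with $g$ as in \S\ref{states}. If $\vartheta<\vartheta_0$ then $K$ and $K^*$ agree to within $T^g$, and they have the same $W$.

So if (i) fails, half of the points have a neighbour with $\vartheta\geq\vartheta_0$. We may take $\vartheta$ to be constant, and at a cost $O(t)$ we may assume that $\vartheta\leq e$. Up to a dilation by $T^{O(t)}$, the set $K+K^*$ lies in the body with parameters $(a,c-\vartheta)$. We claim that $K\cap K^*$ similarly lies in the body with parameters $(a+\vartheta,c)$. The lemma will then follow from (\ref{super}).

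Let $z\in K\cap K^*$, and let $u_j'$ be the coefficient of $\tau'^j$ in $F_z$, for any $j\geq1$. Then
$$
F_z(\tau,\chi)-F_z(\tau,\chi^*)=(\chi-\chi^*)\sum_{j\geq1}u_j'(\chi^{j-1}+\chi^{j-2}\chi^*+\cdots+\chi^{*\,j-1})
$$
is $\lx T^{O(t)-e}$. For polynomials of bounded degree the norm of a product is comparable to the product of the norms. So the sum is $\lx T^{O(t)-\vartheta}$. Now $\chi$ and $\chi^*$ are linear up to negligible terms, with slopes which are units of the same sign. The $j$-th bracket therefore has degree $j-1$ and unit leading coefficient, up to negligible terms. It follows that every $u_j'$ is $\lx T^{O(t)-\vartheta}$. The bound for $M_z$ gives the same estimate for the remaining coefficients of $F_z$, as required.
\end{proof}

Our last lemma creates tied states, and lengthens existing ones.

\begin{lem}\label{join}
Let a state with $Dd>e\geq0$ be attained. Suppose that $W\cap K_0\subseteq T^{o(1)}K$ and that neighbours have the same $W$. Suppose also that $W$ is oblique, that $\be_0\notin\oW$, and that $u_2,u_2'$ do not both vanish on $\oW$. Then either $e>0$ and $\Omega$ is isolated, or
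$$
(a-2t,\ c,\ \mu-t,\ \mu'-t,\ m,\ \phi+t,\ \kappa-t)
$$
is attained.
\end{lem}

\begin{proof}
Let $Z=\partial+\lambda\partial'$ span $\mathfrak{s}$. Since $Z^2z=2(u_2+\lambda^2u_2')\be_0$, we have $u_2=-\lambda^2u_2'$ on $\oW$. Choose a bounded $z_0\in W$ with $u_2(z_0)=1$, and a vector $z_1\in W$ which reduces to $Zz_0$. For $z\in\oW$ the vector $Zz-u_2(z)z_1$ is a multiple of $\be_0$. Hence, modulo negligible quantities,
\begin{equation}\label{Zz}
Zz=u_2(z)z_1,\qquad Zz_1=0.
\end{equation}
Moreover $F_{z_1}$ is linear, with unit coefficients of $\tau$ and $\tau'$, and it vanishes on a line of slope $\lambda$.

It is enough to find an admissible $\chi$ with the following property.
\begin{quote}
$(*)$ For bounded $z\in W$ the polynomial $T^eM_z$ is bounded, and is constant modulo negligible terms. For $z=z_1$ it is negligible.
\end{quote}
For then the new body contains both $W\cap K$ and $T^tz_1$, up to a bounded dilation. So the degree of $W$ increases by $t$, and Lemma \ref{type} gives the new value of $\kappa$.

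If $e=0$ we take the graph of $\chi$ to be the line $F_{z_1}=0$, and $(*)$ follows from (\ref{Zz}). Now let $e>0$. The given $\chi$ reduces to this line, since $M_{z_1}$ is negligible. Along it $\partial'F_{z_0}$ reduces to $\beta(\tau-\tau_0)$, with $\beta$ a unit and $\tau_0$ bounded. We subtract from $\chi$ the terms of degree at most $D$ in
$$
\frac{M_{z_0}(\tau)-M_{z_0}(\tau_0)}{\beta(\tau-\tau_0)}.
$$
By (\ref{coeff}) the $j$-th coefficient here is $\lx\min(T^{-e},T^{-(j-1)d})$. Thus $\chi$ remains admissible, and $K$ changes only by a bounded dilation. Since $Dd>e$, the new $T^eM_{z_0}$ is constant modulo negligible terms.

Suppose that $\Omega$ is not isolated. By Lemma \ref{type}, some point has a neighbour within a bounded distance of $(\tau^*,\lambda\tau^*)$, where $|\tau^*|$ is a positive power of $T$. Let $\chi^*$ be its curve. For bounded $z\in W$, equation (\ref{Zz}) shows that $z^*=z-\tau^*u_2(z)z_1$ has bounded coordinates at the neighbour. So does $z_1$. Hence, on the interval $|\tau-\tau^*|\leq1$, both $F_{z^*}(\tau,\chi^*)$ and $F_{z_1}(\tau,\chi^*)$ are $\lx T^{-e}$. Near the neighbour $\partial'F_{z_1}$ is a unit and $\partial'F_{z^*}$ is bounded. On this interval we therefore have
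$$
\chi^*-\chi\lx|M_{z_1}|+T^{-e},\qquad M_z-\tau^*u_2(z)M_{z_1}\lx|M_{z_1}|+T^{-e}.
$$
Taking $z=z_0$ gives $T^eM_{z_1}\lx|\tau^*|^{-1}$ there. Each coefficient of $T^eM_{z_1}$ is a unit or negligible, so all must be negligible. It follows that $T^eM_z$ is bounded near $\tau^*$ for every bounded $z\in W$. Its non-constant coefficients are then negligible as well. This establishes $(*)$, which holds throughout $\Omega$ by our conventions.
\end{proof}

\section{Proof of Theorem \ref{pairs} --- the extremal argument}

For any state put $m_0=m-e$ and $\phi_0=\phi-e$. We consider the seven linear forms
$$
\Psi=\phi_0+Aa-B\mu-B'\mu'-Cm_0-E\kappa
$$
whose coefficients are as follows.
$$
\begin{array}{c|ccccccc}
&\Psi_0&\Psi_1&\Psi_2&\Psi_3&\Psi_3'&\Psi_4&\Psi_5\\\hline
A&0&1/2&1&2&2&3&5\\
B&0&0&0&0&2&1&3\\
B'&0&0&0&2&0&1&3\\
C&0&1/2&5/6&1&1&5/3&2\\
E&1&1&4/3&1&1&5/3&1
\end{array}
$$
By inspection, each of them satisfies
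\begin{gather}
E\geq1,\qquad A-C\geq\tfrac13(B+B')\geq0,\label{P1}\\
1+2A=B+B'+2C+E,\label{P2}\\
B+B'+2E\geq\tfrac43(1+A),\label{P3}\\
1+\min\big(B,\tfrac12(B+1)\big)+\min\big(B',\tfrac12(B'+1)\big)\geq A.\label{P4}
\end{gather}
These relations will show that the forms do not decrease under suitable moves. We first use Lemma \ref{large} to dispose of the states from which no such move is available.

\begin{lem}\label{exit}
Let a state with $m\leq N/2$ be attained. If $\mu$ or $\mu'$ is less than $a/3$, replace it by $a/3$. Suppose that all seven forms then exceed $5/12$. Then $a>5/6$ and $d>0$, and it is not the case that
\begin{equation}\label{stuck}
e\geq d\quad\text{and}\quad d\leq y(\tfrac32e+d).
\end{equation}
\end{lem}

\begin{proof}
We work with the new values of $\mu$, $\mu'$ and $d$, and suppose that $\mu\leq\mu'$. Put
$$
\eta=m_0-2a+3\mu-\phi_0,\qquad\gamma_0=3a-3\mu'-m_0.
$$
Then
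\begin{align*}
2\Psi_1&=\phi_0-2\kappa-(\eta-d),&\Psi_2&=\tfrac16m_0-(\eta-d)-\tfrac43\kappa,\\
\Psi_3&=3\mu-2\mu'-\eta-\kappa,&\Psi_4&=\mu'-\mu+\tfrac23\gamma_0-(\eta-d)-\tfrac53\kappa,\\
\Psi_5&=\gamma_0-\eta-\kappa.
\end{align*}
We apply Lemma \ref{tent} with $S_1=2a-3\mu$ and $S_2=3c-3\mu'$, so that $L=\phi+\eta$ and $\gamma=\gamma_0+2e$. If $r\leq n$ then (\ref{tent1}) gives $\eta\geq\nu$, since $\phi>0$. If $r>n$ it gives
\begin{equation}\label{etanu}
(1-y_1)(\eta-\nu)>2y_1e,
\end{equation}
since $\gamma_0>\eta$. In either case $\eta\geq\nu\geq0$, and therefore $5/6<\Psi_0+\Psi_5\leq a$.

Now suppose that $d=0$ or that (\ref{stuck}) holds. If $y<0$ this means that $d=0$. If $y>0$ it means that (\ref{stuck}) holds, and then $2y_1e\geq\frac43(1-y_1)d$. So in both cases (\ref{etanu}) and the bound $\eta\geq\nu$ yield
\begin{equation}\label{etad}
\eta\geq\nu+\tfrac43d.
\end{equation}
Hence $\Psi_2\leq m/6-\nu=\nu(N-6)/6$. This is at most $5/12$ when $n\leq5$, so we may assume that $n\geq6$.

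We next produce a plain state with $a$ replaced by $3\mu$, and with the same $\kappa$, in which $W$ has degree at least $\phi-2d$. If $d>0$ we use Lemma \ref{shift}(i) and forget $\chi$. If $\mu$ or $\mu'$ has been raised, we subdivide the cells. Lemma \ref{good}(ii) provides good points in most of the new cells near a point of $\Omega$, and their bodies $K_0$ contain the old one up to a bounded dilation. We then change $m$ to the balanced value $m_1=6\mu-\frac32\mu'$. The degree of $W$ becomes at least
$$
\beta=\phi-2d-(1+y)(m-m_1).
$$
Lemma \ref{large} applies with $p=3$ and $2\leq p'\leq3$, so that $\beta\leq2\kappa$. We shall show that, on the contrary, $\beta>2\kappa$.

All remaining inequalities are homogeneous, so we take $\mu=1$ and $\mu'=1+w$. Put
$$
\Lambda=\tfrac32(1-w),\qquad\Gamma=\gamma_0+2d,\qquad e_1=e-d\geq0.
$$
A short calculation gives
\begin{equation}\label{beta}
\beta=\Lambda-\eta-y(\Lambda-\Gamma+e_1).
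\end{equation}
The positivity of $\Psi_3$, $\Psi_4$ and $\Psi_5$ implies that
\begin{equation}\label{three}
1-2w>\kappa+\eta,\qquad\Gamma>\tfrac32\eta+\tfrac52\kappa-\tfrac32w,\qquad\Gamma>\kappa+\eta.
\end{equation}
Moreover $m_0+\gamma_0=6-3w-3d$ and $\Lambda=\frac16(6-3w)+\frac12(1-2w)$. So $\Psi_2$, $\Psi_3$ and $\Psi_5$, together with (\ref{etad}), give
\begin{equation}\label{lam1}
\Lambda>2\kappa+\tfrac53\eta-\tfrac12d\geq2\kappa+\eta.
\end{equation}
From the first part of (\ref{three}) we also have
\begin{equation}\label{lam2}
\Lambda>\tfrac32(\kappa+\eta+w).
\end{equation}

Suppose first that $y<0$. Then $d=0$ and $\beta=\Lambda-\eta-y(L-\Lambda)$. By (\ref{tent2}) we have $-y\leq\eta/L$. Thus $\beta\geq\min(\Lambda-\eta,\Lambda\phi/(\phi+\eta))$. Since $\Psi_1>0$ we have $\phi>2\kappa$, and (\ref{lam1}) yields $\beta>2\kappa$.

Now let $y>0$. We may add $(c-3\mu')_+$ to $S_2$, and then (\ref{tent2}) becomes
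\begin{equation}\label{room}
y\{\Gamma+2e_1+(e_1-3w)_+\}\leq\eta.
\end{equation}
If $\Gamma\leq\frac23\Lambda$, it follows from (\ref{beta}) and (\ref{room}) that $\beta\geq\Lambda(\Gamma-\eta)/\Gamma$. When $\kappa+\eta\geq3w$ we have $\Gamma-\eta>2\kappa$ by (\ref{three}), and (\ref{lam1}) gives $\beta>2\kappa$. When $\kappa+\eta<3w$ we have $\Lambda>2(\kappa+\eta)$ by (\ref{lam2}), and $\Gamma-\eta>\kappa$ gives the same conclusion.

If $\Gamma>\frac23\Lambda$, then (\ref{beta}) and (\ref{room}) give $\beta\geq\Lambda-\frac32\eta$. This exceeds $2\kappa$ when $\kappa\leq3w$, by (\ref{lam2}). It also does so when $\kappa>3w$ and $\Lambda\geq\Gamma$, by (\ref{three}).

There remains the case in which $\kappa>3w$ and $\Gamma>\Lambda$. Here
$$
\tfrac23\Gamma>1-w>w+\kappa+\eta\geq\tfrac54(w+d).
$$
We use (\ref{room}) with $(e_1-3w)_+\geq\frac58(e_1-3w)$, followed by (\ref{stuck}), to obtain
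$$
\tfrac23\eta\geq y(\tfrac23\Gamma+\tfrac74e_1-\tfrac54w)\geq y(\tfrac74e_1+\tfrac54d)\geq ye_1+\tfrac12d.
$$
Hence $\beta\geq\Lambda-\eta-ye_1\geq\Lambda-\frac53\eta+\frac12d>2\kappa$, by (\ref{lam1}).
\end{proof}

We can now prove Theorem \ref{pairs}. If it is false, then it fails along a sequence with $T\to\infty$ and $\ve\to0$. After dyadic subdivision we obtain an attained plain state with
$$
a=c=m=N/2,\qquad\mu=\mu'=N/4,\qquad\phi-\kappa\geq4/9.
$$
Lemma \ref{tent} gives $\kappa<\phi\leq\mu$. So by (\ref{P2}) each form has the value $\phi-\kappa+(E-1)(\mu-\kappa)\geq4/9$.

Let $\Xi=c+\mu+\mu'-a/2$, which lies in $[0,N]$. Among the attained states with $d\geq0$, $\mu,\mu'\geq1/4$ and $m\leq N/2$, choose one which maximises
$$
\min\Psi-\Xi/D.
$$
This is possible by compactness. For this state every form is at least $4/9-1/100$, which exceeds $5/12+1/100$. Lemma \ref{exit} shows that $d>0$, that $\mu,\mu'>5/18$, and that (\ref{stuck}) is false. A small change therefore keeps us in the permitted range, provided that $m$ does not increase. We shall reach a contradiction by lowering $\Xi$ without lowering any of the forms.

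\medskip\noindent\emph{Plain states.} Here $k=k'=2$, and we use (\ref{phidot}) and (\ref{kapdot}). In the first five cases the new state is plain, and $\Xi$ clearly decreases.

\begin{enumerate}
\item If a side is free of height $0$, we move that side alone, with $\alpha=0$. Then $\dot\phi=0$ and $\dot\Psi\geq0$.

\item Otherwise, if some side is free, take $\alpha=1$. Give a free side of height $h$ the rate $\sigma=1/h$, and any other side the rate $1/2$. The coordinate $u_0$ and the change in $a$ contribute $1-A$ to $\dot\Psi$. The side $x$ contributes $B$ if $h=1$, and $(B+1)/2$ if $h=2$. If it is not free it contributes at least $(B+E)/2$. The side $x'$ is similar, and $\dot\Psi\geq0$ by (\ref{P4}).

\item If $\mathfrak{s}=0$ we use $(\frac43,1,1)$. Then $\dot\phi\geq-4/3$ and $\dot\kappa=-2$, and we apply (\ref{P3}).

\item Suppose that $W$ is oblique and that $u_2=u_2'=0$ on $\oW$. Then $\be_0\notin\oW$, since neither side is free. So $u_1+\lambda u_1'=0$ on $\oW$. The move $(0,1,1)$ has $\dot\phi\geq-1$ and $\dot\kappa=-1$, which suffices.

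\item Suppose that $W$ is oblique, that $u_2,u_2'$ do not both vanish on $\oW$, and that $\be_0\in\oW$. Applying $\partial+\lambda\partial'$, we see that $\oW$ also contains a non-zero combination of $\be_1$ and $\be_1'$. So every active set contains $u_0$ and at least one of $u_1,u_1'$. The move $(1,\frac12,\frac12)$ has $\dot\phi\geq3/2$ and $\dot\kappa=-1/2$, and we apply (\ref{P4}).

\item In the remaining case Lemma \ref{join} applies. It gives $\dot\phi_0=-1$ and $\dot m_0=-2$, so that $\dot\Psi=0$ by (\ref{P2}), while $\dot\Xi=-1$.
\end{enumerate}

\noindent\emph{Tied states.} If $Dd\leq e$ then $d\leq1/200$. Lemma \ref{shift}(i) then gives a state with $d=0$, in which each form has fallen by at most $1/200$, by (\ref{P1}). This contradicts Lemma \ref{exit}. Hence $Dd>e$.

Suppose that $T^eM_z$ is not bounded for $z\in W\cap K_0$. Then lowering $c$ by $t$ increases the degree of $W$ by at least $t$, as one sees by diagonalising the two norms on $W$ simultaneously. We also lower $m$ by $t$, which costs at most $2t$. Now $m_0$ is unchanged, $\phi_0$ has not fallen, and $\Xi$ has decreased. So we may assume that $W\cap K_0\subseteq T^{o(1)}K$. In particular $M_z$ vanishes for $z\in\oW$, whence $\be_0\notin\oW$ and $u_2=-\chi_1^2u_2'$ on $\oW$.

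If $u_2=0$ on $\oW$, then $u_0$ and $u_1$ are multiples of $u_1'$ there. Raising $a$ by $t$, with $c$ fixed, therefore lowers the degree by at most $t$. Then $\dot\Psi\geq A-C\geq0$ and $\dot\Xi=-1/2$. So we may assume that $u_2$ does not vanish on $\oW$. It follows that neither side is free.

We next apply Lemma \ref{fork}, and suppose that its second alternative holds. For the first of the two states we also lower $m$ by $\vartheta$. Then no form decreases, and $\Xi$ falls by $\vartheta$. For the second state each form increases by $(A-C)\vartheta-O(t)$, and $\Xi$ falls by $\vartheta/2$. If $\vartheta\leq d$ this contradicts maximality once $t$ is small, because $\vartheta\geq\vartheta_0$. If $\vartheta>d$, the replacement in Lemma \ref{exit} raises each of $\mu$ and $\mu'$ by at most $\vartheta/3$. By (\ref{P1}) the forms still exceed $5/12$, and that lemma is contradicted.

We may therefore assume that neighbours have the same $W$. By Lemmas \ref{type} and \ref{join}, either $\Omega$ is isolated or we can argue exactly as in case 6 above. Suppose finally that $\Omega$ is isolated. We apply Lemma \ref{shift}(ii), and lower $m$ by $(\ell-\frac43)t$ so that $m_0$ is unchanged. Then $\Xi$ decreases, and
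$$
\dot\phi_0=-\tfrac23-y(\ell-\tfrac43),\qquad\dot\kappa=-2.
$$
If $y(\ell-\frac43)\leq\frac23$ then no form decreases, by (\ref{P3}). Otherwise $y>0$ and $\ell\geq3$. But then $e\geq d$ and $y(e/d+\frac23)>\frac23$, so that (\ref{stuck}) holds. This last contradiction proves Theorem \ref{pairs}, and with it Theorems \ref{main} and \ref{denoms}.

\end{document}
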